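\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vre}{\varrho_\varepsilon}
\newcommand{\ue}{u_\varepsilon}
\newcommand{\The}{\Theta_\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

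\title{On the low Mach number limit of viscous flows with large variations of potential temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider global weak solutions of the compressible Navier--Stokes system with a transported potential temperature $\Theta$. The data are ill-prepared, and $\Theta$ is a bounded measurable function with variations of order one. Every low Mach number limit is shown to solve the inhomogeneous incompressible Navier--Stokes system, with the kinetic energy of trapped sound added to the gravitational potential. The extra term vanishes for all times, and the velocities converge strongly, in three cases: for all data in the plane; for all piecewise constant $\Theta$ in $\R^3$, with arbitrary interfaces; and for generic bounded or H\"older continuous $\Theta$, even on the torus. For smooth $\Theta$, the term vanishes in $\R^3$ as long as the incompressible flow is regular, while on the torus it can change the limit equation.
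\end{abstract}

\tableofcontents

\section{Introduction}

Sound-proof models in meteorology and astrophysics are applied to flows carrying parcels whose density differs from that of their surroundings by a finite factor \cite{ABRZ,Du}. The theory of global weak solutions covers a much narrower regime. Feireisl, Klein, Novotn\'y and Zatorska \cite{FKNZ} justified the low Mach number limit when the \emph{potential temperature} $\Theta$ deviates from a constant by the square of the Mach number. Sound then travels through a fixed smooth medium and can be removed by linear spectral theory. In this paper the variations of $\Theta$ are of order one. The acoustic medium becomes an unknown of the problem. It is stirred by a velocity field of finite energy, and it is not known to remain continuous.

The primitive system is
\begin{gather}
\partial_t\vr+\Div(\vr u)=0,\label{i1}\\
\partial_t(\vr u)+\Div(\vr u\otimes u)+\frac{1}{\gamma\ep^2}\nabla(\vr\Theta)^\gamma=\Div\bS(\nabla u)+\vr\nabla F,\label{i2}\\
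\partial_t(\vr\Theta)+\Div(\vr\Theta u)=0,\label{i3}
\end{gather}
for the density $\vr$, the velocity $u$, and $\Theta$, in dimension $d=2$ or $3$. Here $\gamma>d/2$ and
\[
\bS(\nabla u)=\mu\Big(\nabla u+\nabla^tu-\frac2d\Div u\,\mathbb I\Big)+\lambda\Div u\,\mathbb I,\qquad\mu>0,\ \lambda\ge0 .
\]
The Mach number is $\ep$. The Froude number is one, so that buoyancy is of order one, as it is in \cite{FKNZ}. The fluid fills
\[
\Omega=\R^k\times\T^{d-k},\qquad 0\le k\le d,\qquad\T=\R/2\pi\mathbb Z,
\]
and $F\in W^{1,\infty}(\Omega)$. The length of the periods plays no role. By reflection, this setting includes both slabs of \cite{FKNZ}, with complete slip at the lids and constant gravity.

Formally, $\vr\Theta\to1$ as $\ep\to0$, and one expects the inhomogeneous incompressible Navier--Stokes system, see Lions \cite{Li}. This is the case $\K=0$ of
\begin{equation}\label{target}
\begin{gathered}
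\Div v=0,\qquad\partial_t\vr+\Div(\vr v)=0,\\
\partial_t(\vr v)+\Div(\vr v\otimes v)+\nabla\Pi=\mu\Delta v+\vr\nabla(F+\K).
\end{gathered}
\end{equation}
The additional potential $\K$ will be the mean kinetic energy of the sound per unit mass. If $\vr$ is constant, it can be absorbed in the pressure $\Pi$.

For weak solutions and ill-prepared data, the isentropic limit was established by Lions and Masmoudi \cite{LM}, Desjardins and Grenier \cite{DG}, and Desjardins et al.\ \cite{DGLM}. Entropy variations vanishing with $\ep$ are treated in \cite{FN,FKNZ}. For variations of order one, Bresch, Desjardins, Grenier and Lin \cite{BDGL} analyzed weak solutions on the torus formally and predicted an acoustic force in the mean flow equation; see \cite{MS2} for the inviscid problem. The rigorous theorems of M\'etivier and Schochet \cite{MS1} and Alazard \cite{Al} concern smooth solutions in $\R^d$ on a short time interval. Recent work on this system and on related two-fluid models deals with well-prepared data \cite{Le} or with strong solutions in critical Besov spaces \cite{LL,LNW}. To our knowledge, the limit of weak solutions with ill-prepared data and large entropy variations has remained open in the whole space and on the torus.

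We first prove that every limit solves \eqref{target}, and that $\K(t)$ is a sum of squares of acoustic eigenmodes of the instantaneous medium $\vr(t)$. The principle that a loss of compactness must be carried by eigenfunctions is due to M\'etivier and Schochet \cite{MS1}, who used defect measures in the spirit of G\'erard \cite{Ge}. The version given here needs no regularity of the medium. It also retains the information supplied by viscosity: the velocity of each mode lies in $W^{1,2}$.

The main task is then to exclude these modes. The usual argument relies on unique continuation, which is not available for measurable coefficients in three dimensions. We use three different mechanisms.
\begin{itemize}
\item In the plane, a quasiconformal map turns the eigenvalue problem into a Schr\"odinger equation with a short range potential.
\item In a piecewise constant medium, a $W^{1,2}$ mode must be irrotational, however wild the interfaces are. This again leads to a Schr\"odinger equation.
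\item In a generic medium, a $W^{1,2}$ mode vanishes for purely local reasons, and the relevant roughness survives transport. This is an interior counterpart of the boundary layer damping found in \cite{DGLM}. It needs neither walls nor dispersion.
\end{itemize}

Section \ref{W} contains the definitions and the results. Uniform bounds are collected in Section \ref{B}, and the limit system is identified in Section \ref{A}. Section \ref{N} develops the three mechanisms. Smooth media are treated in Section \ref{S}, and Section \ref{C} lists what is left open.

\section{Weak solutions, main results}\label{W}

\subsection{Weak solutions to the primitive system}

Fix $T>0$ and constants $0<\underline\Theta<1<\overline\Theta$. Put $Z=\vr\Theta$ and
\[
H(Z)=\frac{Z^\gamma}{\gamma(\gamma-1)},\qquad H(Z|r)=H(Z)-H'(r)(Z-r)-H(r).
\]
For small $\ep$, the function $\tilde Z_\ep=(1+(\gamma-1)\ep^2F)^{1/(\gamma-1)}=1+O(\ep^2)$ satisfies $\nabla\tilde Z_\ep^\gamma=\gamma\ep^2\tilde Z_\ep\nabla F$. The energy is
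\[
\E_\ep=\int_\Omega\Big[\frac12\vr|u|^2+\frac1{\ep^2}H(Z|\tilde Z_\ep)\Big]\dx .
\]

\begin{Definition}\label{Dweak}
A triple $[\vr,u,\Theta]$ is a \emph{weak solution} of \eqref{i1}--\eqref{i3} if
\[
\vr\ge0,\quad\underline\Theta\le\Theta\le\overline\Theta,\quad u\in L^2(0,T;W^{1,2}(\Omega)),\quad\E_\ep\in L^\infty(0,T),
\]
and the following conditions hold. Equation \eqref{i2} and the equations
\begin{equation}\label{ren}
\partial_t(\vr G(\Theta))+\Div(\vr G(\Theta)u)=0,\qquad G\in C(\R),
\end{equation}
are satisfied, with their initial data, against test functions in $C_c^\infty([0,T)\times\Omega)$. Moreover, for a.a.\ $\tau$,
\begin{equation}\label{en}
\E_\ep(\tau)+\int_0^\tau\!\!\int_\Omega\bS(\nabla u):\nabla u\dx\dt\le\E_\ep(0)+\int_0^\tau\!\!\int_\Omega\vr(1-\Theta)\nabla F\cdot u\dx\dt .
\end{equation}
\end{Definition}

This is the concept of solution used in \cite{FKNZ}. When $\vr$ is locally square integrable, \eqref{ren} follows from \eqref{i1} and \eqref{i3} by \cite{DL}. For the existence theory we refer to \cite{MMNP}, which is written for bounded domains, and to \cite[Section 6]{FKNZ}. Our results concern any family of weak solutions. We always use the representatives of $\vr G(\Theta)$ and $\vr u$ that are weakly continuous in time.

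The initial data are \emph{ill-prepared}. We assume only that
\begin{equation}\label{data}
\begin{gathered}
\sup_\ep\E_\ep(0)<\infty,\qquad\underline\Theta\le\Theta_{0,\ep}\le\overline\Theta,\qquad\Theta_{0,\ep}-1\to\Theta_0-1\ \text{ in }L^1(\Omega),\\
\vr_{0,\ep}u_{0,\ep}\to\vr_0u_0\ \text{ in }\mathcal D'(\Omega),\qquad\text{where }\vr_0=1/\Theta_0,\quad u_0\in L^2(\Omega).
\end{gathered}
\end{equation}

\subsection{Solutions to the target system}

Let $v_0$ be the orthogonal projection of $u_0$ onto solenoidal fields in $L^2(\vr_0\dx)$. Given $\K\in L^1(0,T;W^{1,1})$, a \emph{weak solution} of \eqref{target} consists of a solenoidal field $v\in L^\infty(0,T;L^2)\cap L^2(0,T;W^{1,2})$ and a bounded solution $\vr$ of the continuity equation with datum $\vr_0$, such that
\begin{multline}\label{wt}
\int_0^T\!\!\int_\Omega\big[\vr v\cdot\partial_t\varphi+(\vr v\otimes v-\mu\nabla v):\nabla\varphi+\vr\nabla(F+\K)\cdot\varphi\big]\dx\dt\\
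=-\int_\Omega\vr_0v_0\cdot\varphi(0)\dx
\end{multline}
for all solenoidal $\varphi\in C_c^\infty([0,T)\times\Omega;\R^d)$.

\begin{Definition}
Let $\vr=\vr(x)$ be bounded above and below by positive constants. A field $w\in W^{1,2}(\Omega;\R^d)$ is a \emph{trapped mode} of $\vr$ if there are $\omega>0$ and $q\in W^{1,2}(\Omega)$ with
\begin{equation}\label{mode}
\vr w=\nabla q,\qquad\Div w=-\omega^2q .
\end{equation}
\end{Definition}

In the next definition, and whenever convenient, functions on $\Omega$ are lifted periodically to $\R^d$.

\begin{Definition}\label{Drough}
A point $x$ is \emph{rough} for $\theta\in L^\infty(\Omega)$ if there are $r_n\downarrow0$ and $\beta_n\in C^1(\R)$, with $|\beta_n|\le1$ and $r_n\|\beta_n'\|_\infty\to0$, such that
\[
\beta_n(\theta(x+r_n\,\cdot))\to h\quad\text{weakly-}*\text{ in }L^\infty(\R^d),
\]
where $h(y)$ is not a function of a single linear coordinate $y\cdot e$. The function $\theta$ is \emph{rough} if almost every point is rough for it.
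\end{Definition}

Thus, along some sequence of scales, $\theta$ oscillates more than a Lipschitz function can, and it does not do so in parallel layers. This is the typical behavior below Lipschitz regularity.

\begin{Proposition}\label{Pgen}
Let $\mathcal X$ be either $L^1\cap L^\infty(\Omega)$, or the closure of $C_c^\infty(\Omega)$ in $L^1\cap C^{0,\alpha}(\Omega)$ for some $0\le\alpha<1$. Then the rough functions contain a dense $G_\delta$ subset of $\mathcal X$.
\end{Proposition}

\subsection{Main results}

The first theorem identifies the limit for arbitrary data.

\begin{Theorem}\label{T1}
Let $[\vre,\ue,\The]$ be weak solutions of \eqref{i1}--\eqref{i3} on $(0,T)\times\Omega$ with data satisfying \eqref{data}. Every sequence $\ep\to0$ has a subsequence along which
\begin{align*}
\vre\to\vr,\quad\The&\to1/\vr&&\text{in }L^1_\loc([0,T]\times\Omega),\\
\ue&\to v&&\text{weakly in }L^2(0,T;W^{1,2}(\Omega)),\\
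\tfrac12|\ue-v|^2&\to\K&&\text{weakly in }L^1_\loc([0,T]\times\Omega).
\end{align*}
Here $\K\in L^\infty(0,T;L^1)\cap L^2(0,T;W^{1,1})$, and $[\vr,v]$ is a weak solution of \eqref{target}. For a.a.\ $t$ there are at most countably many trapped modes $w_j$ of $\vr(t)$ such that
\[
\K(t)=\frac12\sum_j|w_j|^2 .
\]
\end{Theorem}

Our principal result is the following. It requires no smallness and no restriction on $T$.

\begin{Theorem}\label{T2}
In the setting of Theorem \ref{T1}, assume one of the following:
\begin{itemize}
\item[(a)] $\Omega=\R^2$;
\item[(b)] $\Omega=\R^3$, and $\Theta_0$ takes its values in a set of Lebesgue measure zero, for instance a finite set;
\item[(c)] $\Omega=\R^k\times\T^{d-k}$ is arbitrary, and $\Theta_0$ is rough.
\end{itemize}
Then $\K=0$. That is, $\ue\to v$ strongly in $L^2_\loc([0,T]\times\Omega)$, and $[\vr,v]$ is a weak solution of the inhomogeneous incompressible Navier--Stokes system.

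In case (a) with $F=0$, the limit is the unique weak solution satisfying the energy inequality, and the whole family converges.
\end{Theorem}

By Proposition \ref{Pgen}, case (c) applies to generic $\Theta_0-1\in\mathcal X$. For smooth $\Theta_0$ the answer depends on the geometry.

\begin{Theorem}\label{T3}
In the setting of Theorem \ref{T1}, let $\Omega=\R^3$, $F=0$, and $\Theta_{0,\ep}=\Theta_0$ with $\Theta_0-1\in C_c^\infty$. Let $Z_{0,\ep}=1+\ep s_{0,\ep}$, where $s_{0,\ep}$ is bounded in $L^\infty$ and $(s_{0,\ep},u_{0,\ep})\to(s_0,u_0)$ in $L^2$. Suppose that \eqref{target} with $\K=0$ and data $[\vr_0,v_0]$ has a solution $[\hat\vr,\hat v]$ such that $\hat\vr-1,\hat v\in C^1([0,T];W^{3,2})$. Then $\K=0$ and $[\vr,v]=[\hat\vr,\hat v]$.
\end{Theorem}

\begin{Theorem}\label{T4}
Let $\Omega=\T^3$, $F=0$, and $0<\alpha<1$. There are smooth $\Theta_0$ and $u_0$ such that the following holds for $Z_{0,\ep}=1$ and $u_{0,\ep}=u_0$.
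\begin{itemize}
\item[(i)] If $\Theta_{0,\ep}=\Theta_0$, classical solutions exist on a time interval independent of $\ep$. None of their limits solves \eqref{target} with $\K=0$ on any interval $(0,T)$.
\item[(ii)] There are smooth $\Theta_{0,\ep}\to\Theta_0$ in $C^{0,\alpha}$ for which every limit of weak solutions has $\K=0$.
\end{itemize}
\end{Theorem}

So the force predicted in \cite{BDGL} does occur, and some hypothesis on $\Theta_0$ is necessary in case (c). By part (ii), the limit flow on the torus is not determined by the limit of the data, even when the data converge in $C^{0,\alpha}$.

\section{Uniform bounds, weak convergence}\label{B}

Constants $c$ do not depend on $\ep$, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$. We write $L^pL^q$ for $L^p(0,T;L^q(\Omega))$.

\subsection{Estimates based on the energy inequality}

As in \cite{FN,FKNZ}, let $[f]_\ess=f\,1_{\{1/2\le Z_\ep\le2\}}$ and $[f]_\res=f-[f]_\ess$. Put $s_\ep=(Z_\ep-\tilde Z_\ep)/\ep$. For small $\ep$, strict convexity gives
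\begin{equation}\label{coer}
\ep^2[s_\ep]_\ess^2+[1+Z_\ep^\gamma]_\res\le cH(Z_\ep|\tilde Z_\ep).
\end{equation}
Let $m_\ep=\vre|\The-1|$. By \eqref{data} and \eqref{coer}, $m_\ep(0)$ is bounded in $L^1$. Test \eqref{ren} with $\phi^2$, where $\phi=\phi(x)$ is Lipschitz and compactly supported. The Cauchy--Schwarz inequality yields
\begin{equation}\label{mom}
\big\|\phi\sqrt{m_\ep(\tau)}\big\|_2\le\big\|\phi\sqrt{m_\ep(0)}\big\|_2+c\|\nabla\phi\|_\infty\int_0^\tau\|\sqrt{\vre}\ue\|_2\dt .
\end{equation}
Letting $\phi\uparrow1$ with $\|\nabla\phi\|_\infty\to0$, we get $\|m_\ep(\tau)\|_1\le c$. Hence the last integral in \eqref{en} is at most $c\int_0^\tau\|\sqrt{\vre}\ue\|_2\dt$. Since $\int\bS(\nabla u):\nabla u\ge\mu\|\nabla u\|_2^2$, Gronwall's lemma gives
\begin{equation}\label{b1}
\begin{gathered}
\|\E_\ep\|_{L^\infty(0,T)}+\|[s_\ep]_\ess\|_{L^\infty L^2}+\|\nabla\ue\|_{L^2L^2}\le c,\\
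\|[1+Z_\ep^\gamma]_\res\|_{L^\infty L^1}\le c\ep^2 .
\end{gathered}
\end{equation}
In particular $\|[\ue]_\ess\|_2\le c$ and $\|[\ue]_\res\|_2^2\le c\ep\|\ue\|_4^2\le c\ep\|\ue\|_{W^{1,2}}^2$. Therefore
\begin{equation}\label{b2}
\|\ue\|_{L^2W^{1,2}}\le c,\qquad[\ue]_\res\to0\ \text{ in }L^2L^2 .
\end{equation}
As $\gamma>d/2$, we have $W^{1,2}\subset L^{2\gamma/(\gamma-1)}$. H\"older's inequality now shows that
\begin{equation}\label{b3}
\|[s_\ep]_\res\|_{L^\infty L^1}+\|[\vre\ue]_\res\|_{L^\infty L^1}\le c\ep,\qquad[\vre|\ue|^2]_\res\to0\ \text{ in }L^1L^1 .
\end{equation}
Thus $Z_\ep\to1$ in $L^\infty L^1_\loc$. Along a subsequence, $\ue\to v$ weakly in $L^2W^{1,2}$, and $v\in L^\infty L^2$. Equation \eqref{i3} gives $\Div v=0$.

\subsection{Compactness of the potential temperature}\label{flow}

We use the following results on Sobolev flows. Let $v\in L^1(0,T;W^{1,2}_\loc(\R^d))$ be solenoidal, with $|v|/(1+|x|)\in L^1L^1+L^1L^\infty$. Then the continuity equation with a bounded datum $f_0$ has a unique bounded solution. It equals $f_0\circ X_t$, where the backward flow $X_t$ is measure preserving and one-to-one outside a null set \cite{DL}. Moreover, $X_t$ is approximately differentiable almost everywhere, see \cite{ALM} and \cite[Section 3]{CDL}. The lift of our $v$ satisfies the growth condition, as one sees by splitting $|v|/(1+|x|)$ at the height $\|v(t)\|_{L^6(\Omega)}$.

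For continuous $G$, \eqref{ren} and \eqref{b1} show that $Z_\ep G(1/\The)$ is precompact in $C_{\rm weak}([0,T];L^\gamma_\loc)$, hence in $C([0,T];W^{-1,2}_\loc)$. We may therefore pass to the limit in its product with $\ue$. Since $Z_\ep\to1$, every weak-$*$ limit of $G(1/\The)$ is a bounded solution of the continuity equation with datum $G(\vr_0)$. By uniqueness it equals $G(\vr)$, where
\begin{equation}\label{lag}
\vr(t)=\vr_0\circ X_t .
\end{equation}
The choices $G(r)=r$ and $G(r)=r^2$ give $1/\The\to\vr$ in $L^2_\loc$. This proves the first convergence in Theorem \ref{T1}, and also
\begin{equation}\label{b4}
[\vre-\vr]_\ess\to0\quad\text{in }L^p_\loc([0,T]\times\Omega)\text{ for all }p<\infty .
\end{equation}
By \eqref{lag}, $\vr(t)$ has the same bounds as $\vr_0$, and $\vr(t)-1\in L^1(\Omega)$. Since $[|\ue|^2]_\ess$ is bounded in $L^2L^{4/3}$, \eqref{b2}--\eqref{b4} imply
\begin{equation}\label{b5}
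(\vre-\vr)\,\ue\otimes\ue\to0\quad\text{in }L^1_\loc([0,T]\times\Omega).
\end{equation}

\section{Identification of the limit}\label{A}

In this section we complete the proof of Theorem \ref{T1}.

\subsection{Acoustic equation}

Let $\ip{\cdot}{\cdot}$ denote the scalar product of $\mathcal H=L^2(\Omega;\R\times\R^d)$, and set
\[
L(s,u)=(\Div u,\nabla s),\qquad B_t(s,u)=(s,\vr(t)u).
\]
On its maximal domain, $L$ is skew-adjoint, and $C_c^\infty$ is a core. Hence $A_t=B_t^{-1}L$ is skew-adjoint for the equivalent scalar product $\ip{\Phi}{\Psi}_t=\ip{B_t\Phi}{\Psi}$.

The kernel of $L$ consists of the pairs $(a,\varphi)$ with $a$ constant and $\Div\varphi=0$, where $a=0$ unless $\Omega=\T^d$. The set $C_c^\infty\cap\ker L$ is dense in $\ker L$. This is clear on $\T^d$. For $k\ge1$, solenoidal fields whose Fourier transform vanishes near the origin are dense. Each of them is the divergence of a skew-symmetric $W^{1,2}$ tensor, which can be cut off and mollified.

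Put
\[
U_\ep=[(s_\ep,\ue)]_\ess,\qquad V_\ep=(s_\ep,\vre\ue).
\]
The family $U_\ep$ is bounded in $L^\infty(0,T;\mathcal H)$. Equations \eqref{i3} and \eqref{i2} read
\begin{equation}\label{ac}
\begin{gathered}
\ep\partial_ts_\ep+\Div(Z_\ep\ue)=0,\\
\ep\partial_t(\vre\ue)+\nabla\Big(\tilde Z_\ep^{\gamma-1}s_\ep+\frac{\gamma-1}{\ep}H(Z_\ep|\tilde Z_\ep)\Big)=\ep f_\ep,
\end{gathered}
\end{equation}
where $f_\ep=\Div(\bS(\nabla\ue)-\vre\ue\otimes\ue)+(\vre-\tilde Z_\ep)\nabla F$. By \eqref{b1}--\eqref{b4}, for each $\Phi\in C_c^\infty(\Omega;\R\times\R^d)$,
\begin{equation}\label{ac2}
\ep\frac{\rm d}{{\rm d}t}\ip{V_\ep}{\Phi}=\ip{U_\ep}{L\Phi}+o(1),\qquad\ip{V_\ep}{\Phi}=\ip{U_\ep}{B_t\Phi}+o(1)
\end{equation}
in $L^2(0,T)$. We may assume that $U_\ep\to U=(s,v)$ weakly-$*$. The first relation gives $LU=0$.

\subsection{Covariance of the acoustic waves}

Let $W_\ep=U_\ep-U$. Apply a diagonal argument to the bounded functions $\ip{W_\ep}{\Phi}\ip{W_\ep}{\Psi}$, with $\Phi,\Psi$ in a countable dense rational subspace of $\mathcal H$. We obtain a subsequence and, for a.a.\ $t$, uniformly bounded non-negative symmetric forms $M_t$ on $\mathcal H$ such that
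\begin{equation}\label{cov}
\int_0^T\ip{W_\ep}{\Phi}\ip{W_\ep}{\Psi}\dt\to\int_0^TM_t(\Phi(t),\Psi(t))\dt .
\end{equation}
This holds first for simple functions of $t$, and then by density for all $\Phi,\Psi\in L^2(0,T;\mathcal H)$. By Bessel's inequality, the trace of $M_t$ is at most $\sup_\ep\|W_\ep\|^2_{L^\infty\mathcal H}$.

\begin{Lemma}\label{Lcov}
For a.a.\ $t$ there are at most countably many $Y_j=(\sigma_j,w_j)\in\mathcal H$ such that
\begin{equation}\label{rep}
M_t(\Phi,\Psi)=\sum_j\ip{Y_j}{\Phi}\ip{Y_j}{\Psi},
\end{equation}
and each $w_j$ is a trapped mode of $\vr(t)$. Moreover,
\begin{equation}\label{sum}
\sum_j\|w_j\|_2^2\le c,\qquad\int_0^T\sum_j\|\nabla w_j\|_2^2\dt\le c .
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: two identities.} For $\Phi,\Psi\in C_c^\infty$, the time derivative of $\ep\ip{V_\ep}{\Phi}\ip{V_\ep}{\Psi}$ tends to zero in $\mathcal D'(0,T)$. Using \eqref{ac2}, \eqref{cov} and $LU=0$, we find
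\begin{equation}\label{com}
M_t(L\Phi,B_t\Psi)+M_t(B_t\Phi,L\Psi)=0\quad\text{for a.a. }t.
\end{equation}
No derivative of $B_t$ has been taken.

If $\Phi\in C_c^\infty\cap\ker L$, the singular terms in \eqref{ac} drop out exactly, and $\ip{V_\ep}{\Phi}$ is bounded in $W^{1,2}(0,T)$. By \eqref{ac2}, $\ip{W_\ep}{B_t\Phi}\to0$ strongly in $L^2(0,T)$. Therefore
\begin{equation}\label{ker}
M_t(B_t\Phi,B_t\Phi)=0\quad\text{for a.a. }t.
\end{equation}
By separability and density, there is one null set of times outside which \eqref{com} holds on the whole domain of $L$, and \eqref{ker} on the whole kernel.

\emph{Step 2: spectral decomposition.} Fix $t$ outside this set, and define $N$ by $\ip{N\Phi}{\Psi}_t=M_t(B_t\Phi,B_t\Psi)$. The operator $N$ is compact, non-negative, and self-adjoint for $\ip{\cdot}{\cdot}_t$. By \eqref{com}, $\ip{Ne^{\tau A_t}\Phi}{e^{\tau A_t}\Psi}_t$ does not depend on $\tau$. So $N$ commutes with the orthogonal group $e^{\tau A_t}$.

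An eigenspace of $N$ with positive eigenvalue is finite dimensional and invariant under this group. It is therefore contained in the domain of $A_t$, and has an orthogonal basis of eigenvectors of $A_t^2$. By \eqref{ker} it is orthogonal to $\ker A_t$. After normalization,
\[
N=\sum_j\ip{Y_j}{\cdot}_t\,Y_j,\qquad A_t^2Y_j=-\omega_j^2Y_j,\qquad\omega_j>0 .
\]
This gives \eqref{rep}, and the trace bound gives the first half of \eqref{sum}. The second component of the eigenvalue equation is $\nabla\Div w_j=-\omega_j^2\vr(t)w_j$. This is \eqref{mode} with $q=-\omega_j^{-2}\Div w_j$.

\emph{Step 3: regularity.} Choose an orthonormal basis $\{E_n\}\subset C_c^\infty$ of $L^2(\Omega;\R^{d\times d})$ whose span is dense in $W^{1,2}$. Apply \eqref{cov} to $\Phi=\Psi=(0,\Div E_n)$ and use \eqref{b2}. For every $m$,
\[
\int_0^T\sum_j\sum_{n\le m}\Big(\int_\Omega w_j\cdot\Div E_n\dx\Big)^2\dt\le\liminf_{\ep\to0}\|\nabla(\ue-v)\|^2_{L^2L^2}.
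\]
Letting $m\to\infty$, we see that for a.a.\ $t$ all $w_j$ lie in $W^{1,2}$, and that \eqref{sum} holds.
\end{proof}

Set $\cR(t)=\sum_jw_j\otimes w_j$ and $\K=\frac12\operatorname{tr}\cR$. The tensor $\cR(t)$ is determined by $M_t$ and is measurable in $t$; no measurable choice of the individual $w_j$ is needed. By \eqref{sum}, $\K\in L^\infty L^1\cap L^2W^{1,1}$. We claim that $z_\ep=\ue-v$ satisfies
\begin{equation}\label{rey}
z_\ep\otimes z_\ep\to\cR\quad\text{weakly in }L^1_\loc([0,T]\times\Omega).
\end{equation}
Let $\psi(t,x)$ be a bounded symmetric matrix field with bounded support, and let $\chi\in C_c^\infty(\Omega)$ equal $1$ on that support. Let $\pi_n$ be the projection onto the first $n$ elements of an orthonormal basis $\{\phi_m\}$ of $L^2(\Omega;\R^d)$. By \eqref{b2}, \eqref{cov} and \eqref{rep},
\[
\int_0^T\ip{\psi z_\ep}{\pi_n(\chi z_\ep)}\dt=\sum_{m\le n}\int_0^T\ip{z_\ep}{\psi\phi_m}\ip{z_\ep}{\chi\phi_m}\dt\to\int_0^T\sum_j\ip{\psi w_j}{\pi_n(\chi w_j)}\dt .
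\]
By Rellich's theorem, $\|(1-\pi_n)(\chi z)\|_2\le\delta_n\|z\|_{W^{1,2}}$ with $\delta_n\to0$. In view of \eqref{b2} and \eqref{sum}, removing $\pi_n$ changes either side by at most $c\delta_n$. This proves \eqref{rey}.

\subsection{Momentum balance}

By \eqref{b5} and \eqref{rey}, $\vre\ue\otimes\ue\to\vr(v\otimes v+\cR)$ weakly in $L^1_\loc$. Also $\vre\ue\to\vr v$ weakly. Testing \eqref{i2} with a solenoidal $\varphi$, we obtain \eqref{wt} with $\vr\cR:\nabla\varphi$ in place of $\vr\nabla\K\cdot\varphi$. It remains to check that
\begin{equation}\label{force}
\int_\Omega\vr\,w\otimes w:\nabla\varphi\dx=\frac12\int_\Omega\vr\,\nabla|w|^2\cdot\varphi\dx
\end{equation}
for each trapped mode $w$. The compactly supported $L^2$ field
\[
w\cdot\nabla\varphi-\varphi\cdot\nabla w+\varphi\Div w
\]
has components $\sum_l\partial_l(w_l\varphi_i-\varphi_lw_i)$, so it is solenoidal. It is therefore orthogonal to $\nabla q=\vr w$. Its last term contributes $-\frac12\omega^2\int\varphi\cdot\nabla q^2=0$, and the other two give \eqref{force}. Summing over $j$ with the help of \eqref{sum}, we obtain Theorem \ref{T1}.

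\section{Absence of trapped modes}\label{N}

To prove that $\K=0$ in Theorem \ref{T2}, it suffices to show that $\vr(t)$ has no non-zero trapped mode. In cases (a) and (b) we reduce this to the following special case of a theorem of Koch and Tataru \cite[Theorem 3]{KT}.

\begin{Theorem}\label{TKT}
Let $\omega>0$ and $P\in L^r(\R^d)$, where $1<r\le3/2$ if $d=2$, and $r=2$ if $d=3$. If $Q\in W^{1,2}(\R^d)$ solves $-\Delta Q=(\omega^2+P)Q$, then $Q=0$.
\end{Theorem}

\subsection{Arbitrary media in the plane}

Case (a) follows from the next lemma with $a=1/\vr(t)$. Quasiconformal maps are the classical tool for local unique continuation in the plane, see \cite{Ale}. Here we also have to control the map at infinity.

\begin{Lemma}\label{Lplane}
Let $a$ be bounded above and below by positive constants, with $a-1\in L^1(\R^2)$. If $\omega>0$ and a real $q\in W^{1,2}(\R^2)$ solves $-\Div(a\nabla q)=\omega^2q$, then $q=0$.
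\end{Lemma}

\begin{proof}
Let $e=\nabla q/|\nabla q|$, with $e=(1,0)$ where $\nabla q=0$. The matrix
\[
\mathbb A=a\,e\otimes e+a^{-1}e^\perp\otimes e^\perp
\]
satisfies $\mathbb A\nabla q=a\nabla q$ and $\det\mathbb A=1$. Identify $\R^2$ with $\mathbb C$ and put
\[
\kappa=\frac{\mathbb A_{22}-\mathbb A_{11}-2{\rm i}\mathbb A_{12}}{\mathbb A_{11}+\mathbb A_{22}+2},\qquad\text{so that}\quad|\kappa|=\frac{|a-1|}{a+1}.
\]
Thus $\kappa\in L^1$ and $\|\kappa\|_\infty<1$. A solution of the Beltrami equation $\bar\partial f=\kappa\,\partial f$ satisfies
\begin{equation}\label{iso}
Df\,\mathbb A\,Df^t=J_f\,\mathbb I,\qquad J_f=\det Df .
\end{equation}

We recall some facts from \cite[Chapters 3--5]{AIM}. The Beurling transform $\mathcal B$ is bounded on $L^r$ for $1<r<\infty$, and there is $p\in(2,3]$ such that $\|\kappa\|_\infty\|\mathcal B\|_{L^r\to L^r}<1$ for $2\le r\le p$. For the compactly supported coefficient $\kappa_n=\kappa1_{\{|z|<n\}}$, there is a unique quasiconformal solution with $f_n(z)=z+O(1/z)$, called the principal solution. It satisfies
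\[
\partial f_n=1+\mathcal B\bar\partial f_n,\qquad\bar\partial f_n=(1-\kappa_n\mathcal B)^{-1}\kappa_n .
\]
Its inverse $g_n$ is the principal solution for a coefficient $\kappa_n^*$ with $|\kappa_n^*|=|\kappa_n|\circ g_n$.

These formulas show that $Df_n-\mathbb I$ is bounded in $L^2\cap L^p$. Consequently
\[
\|\kappa_n^*\|_1=\int|\kappa_n|J_{f_n}\le c\int|\kappa|\,(1+|Df_n-\mathbb I|^2)\le c .
\]
The same formulas for $g_n$ now bound $Dg_n-\mathbb I$ in $L^2\cap L^p$. Then $\bar\partial g_n=\kappa_n^*+\kappa_n^*(\partial g_n-1)$ is bounded in $L^1\cap L^p$. Applying $\mathcal B$, we find that $Dg_n-\mathbb I$ is bounded in $L^r$ for each $1<r\le p$.

Since $p>2$, a subsequence of $f_n-f_n(0)$ converges locally uniformly to a solution $f$ of the Beltrami equation with $Df-\mathbb I\in L^2$. This limit is not constant. By the compactness theorem for quasiconformal maps, it is a quasiconformal homeomorphism of the plane, and the inverses converge locally uniformly to $g=f^{-1}$. Hence $Dg-\mathbb I\in L^{p/2}\cap L^p$, and
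\[
J_g-1\in L^{p/2}(\R^2),\qquad1<p/2\le3/2 .
\]

Composition with a planar quasiconformal map preserves $W^{1,2}_\loc$ and obeys the chain rule. By \eqref{iso}, the function $Q=q\circ g$ satisfies
\[
-\Delta Q=\omega^2J_gQ,\qquad\int|\nabla Q|^2=\int a|\nabla q|^2,\qquad\int J_gQ^2=\int q^2 .
\]
The set $E=\{J_g<1/2\}$ has finite measure. Tile the plane by squares $S$ of area $2|E|+1$. Summing the Poincar\'e inequalities $\int_SQ^2\le c\int_{S\setminus E}Q^2+c\int_S|\nabla Q|^2$, we get $Q\in L^2$. Theorem \ref{TKT} with $P=\omega^2(J_g-1)$ gives $Q=0$.
\end{proof}

\subsection{Piecewise constant media}

From now on the regularity $w\in W^{1,2}$ is essential. Let $w$ be a trapped mode of a density $\vr$, and let $e_1,\dots,e_d$ be the standard basis. For indices $i\ne l$ put
\begin{equation}\label{bfield}
b=w_le_i-w_ie_l .
\end{equation}
Since $\vr w$ is a gradient,
\[
\Div(\vr b)=\partial_i(\vr w_l)-\partial_l(\vr w_i)=0 .
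\]
So $\vr$ solves a stationary continuity equation with a Sobolev velocity field. The commutator lemma of DiPerna and Lions \cite{DL} gives
\begin{equation}\label{curl}
\Div(\beta(\vr)b)=\big(\beta(\vr)-\vr\beta'(\vr)\big)\Div b,\qquad\beta\in C^1(\R).
\end{equation}

Assume (b) and take $\vr=\vr(t)$. By \eqref{lag}, $\vr$ takes its values in a Borel null set $\mathcal N\subset\R$. Let $C\subset\mathcal N$ be compact, and put
\[
\beta_n(r)=\int_0^r\big(1-n\operatorname{dist}(z,C)\big)_+\,{\rm d}z .
\]
Then $\beta_n\to0$ uniformly, while $\beta_n'\to1_C$ pointwise and boundedly. Hence \eqref{curl} gives $1_C(\vr)\,\vr\Div b=0$ a.e. By inner regularity of the distribution of $\vr$ on each ball, countably many such sets $\{\vr\in C\}$ cover almost all of $\R^3$. We conclude that $\Div b=\partial_iw_l-\partial_lw_i=0$.

Thus $w$ is irrotational, and
\[
-\Delta w=-\nabla\Div w=\omega^2w+\omega^2(\vr-1)w .
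\]
Since $\vr-1\in L^1\cap L^\infty$, Theorem \ref{TKT} applies to each component, and $w=0$. This settles case (b).

\subsection{Rough media}

The function $\Theta_0$ is rough if and only if $\vr_0=1/\Theta_0$ is. Case (c) therefore follows from the next two lemmas.

\begin{Lemma}
A rough density has no non-zero trapped mode.
\end{Lemma}

\begin{proof}
Let $x$ be a rough point of $\vr$ that is also a Lebesgue point of $w$ and $\nabla w$. Take $r_n$, $\beta_n$, $h$ from Definition \ref{Drough}. Rescaling \eqref{curl} gives
\[
\Div_y\big[(\beta_n(\vr)b)(x+r_ny)\big]=r_n\big[(\beta_n(\vr)-\vr\beta_n'(\vr))\Div b\big](x+r_ny).
\]
The right-hand side tends to zero in $L^1_\loc$, because $r_n(1+\|\beta_n'\|_\infty)\to0$. Also $b(x+r_n\,\cdot)\to b(x)$ in $L^1_\loc$. Therefore $b(x)\cdot\nabla h=0$ for each of the fields \eqref{bfield}. If $w(x)\ne0$, the vectors $b(x)$ span the orthogonal complement of $w(x)$. Then $h$ depends only on $y\cdot w(x)$, a contradiction. So $w=0$ a.e.
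\end{proof}

\begin{Lemma}
If $\vr_0$ is rough, then so is $\vr(t)$ for every $t$.
\end{Lemma}

\begin{proof}
Write $X=X_t$ for the backward flow on $\R^d$ from Section \ref{flow}. It is approximately differentiable a.e., essentially one-to-one, and measure preserving. By the area formula, its approximate differential has determinant $\pm1$ a.e. Thus, for a.a.\ $x$, the point $X(x)$ is rough for $\vr_0$, and $X$ has an approximate differential $\Lambda$ at $x$ with $|\det\Lambda|=1$.

Fix such an $x$, and take $r_n$, $\beta_n$, $h$ associated with $X(x)$. Put
\[
h_n(y)=\beta_n\big(\vr_0(X(x)+r_ny)\big),\qquad\Lambda_n(y)=\frac{X(x+r_ny)-X(x)}{r_n}.
\]
Then $\beta_n(\vr(t,x+r_n\,\cdot))=h_n\circ\Lambda_n$. The maps $\Lambda_n$ preserve measure and converge to $\Lambda$ locally in measure.

Let $0\le\phi\in C_c(\R^d)$. The functions $\phi\circ\Lambda_n$ converge to $\phi\circ\Lambda$ locally in measure and have the same integral as the limit. By Scheff\'e's lemma they converge in $L^1(\R^d)$. Hence
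\[
\int(h_n\circ\Lambda_n)(\phi\circ\Lambda)=\int(h_n\phi)\circ\Lambda_n+o(1)=\int h_n\phi+o(1)\to\int(h\circ\Lambda)(\phi\circ\Lambda).
\]
So $h_n\circ\Lambda_n\to h\circ\Lambda$ weakly-$*$. As $\Lambda$ is invertible, $h\circ\Lambda$ is not a function of one linear coordinate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pgen}]
Let $\zeta(y)=\sum_{i=1}^d\cos y_i$. For $\delta>0$ and $1/r\in\mathbb N$, define
\[
D_{r,\delta}\theta(x)=\inf_{a\in\R}\int_{\R^d}\Big|\frac{\theta(x+ry)-a}{\delta}-\zeta\Big(\frac xr+y\Big)\Big|e^{-|y|}\,{\rm d}y .
\]
Let $\mathcal U_n$ be the set of $\theta\in\mathcal X$ for which there are such $r,\delta$ with
\[
r\le\frac{\min\{1,\delta\}}n,\qquad\int_{|x|\le n}D_{r,\delta}\theta\dx<2^{-n}.
\]
This set is open. To see that it is dense, choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ for $|x|\le n+1$, and put $\tilde\theta=\theta+\delta\chi\,\zeta(\cdot/r)$. Taking $a=\theta(x)$, we get
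\[
D_{r,\delta}\tilde\theta(x)\le\int_{\R^d}\Big(\frac{|\theta(x+ry)-\theta(x)|}{\delta}+d\,|\chi(x+ry)-1|\Big)e^{-|y|}\,{\rm d}y .
\]
If $\mathcal X=L^1\cap L^\infty$, fix a small $\delta$ and let $r\to0$, using the continuity of translations in $L^1$. In the other spaces, take $\theta\in C_c^\infty$ and $\delta=r^{(1+\alpha)/2}$. Then both $r/\delta$ and $\|\tilde\theta-\theta\|_{\mathcal X}$ are $O(r^{(1-\alpha)/2})$. In either case $\tilde\theta\in\mathcal U_n$ for small $r$.

Now let $\theta\in\bigcap_n\mathcal U_n$, with parameters $r_n,\delta_n$. Then $D_{r_n,\delta_n}\theta(x)\to0$ for a.a.\ $x$. For such $x$, pass to a subsequence with $x/r_n\to y_0$ modulo $2\pi\mathbb Z^d$. For suitable $a_n$,
\[
\frac{\theta(x+r_n\,\cdot)-a_n}{\delta_n}\to\zeta(y_0+\cdot)\quad\text{in }L^1_\loc .
\]
Take $\beta_n(z)=\tanh((z-a_n)/\delta_n)$, so that $r_n\|\beta_n'\|_\infty\le1/n$. The limit $h=\tanh\zeta(y_0+\cdot)$ has isolated maxima, so it is not a function of one coordinate. Thus $\theta$ is rough, and Baire's theorem concludes the proof.
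\end{proof}

\subsection{Convergence of the whole family in the plane}

Let $\Omega=\R^2$ and $F=0$. When $\vr_0$ is bounded above and below and $v_0\in L^2$, system \eqref{target} with $\K=0$ has only one weak solution satisfying the energy inequality \cite{HSWZ,Sk}. So it is enough to verify this inequality for our limit $[\vr,v]$.

Regard $v$ as a solution of the linear problem
\begin{equation}\label{lin}
\partial_t(\vr z)+\Div(\vr v\otimes z)+\nabla\Pi=\mu\Delta z,\qquad\Div z=0,\qquad z(0)=v_0 ,
\end{equation}
in which $v$ is the transporting field. Let $\mathcal P_n$ be the Leray projection composed with the Fourier cut-off to $|\xi|\le n$. The approximations
\[
\mathcal P_n[\vr(\partial_tz_n+v\cdot\nabla z_n)]=\mu\Delta z_n,\qquad z_n=\mathcal P_nz_n,\qquad z_n(0)=\mathcal P_nv_0,
\]
satisfy the energy equality. A weak limit $z$ solves \eqref{lin} and obeys
\[
\frac12\int\vr|z|^2(\tau)\dx+\mu\int_0^\tau\|\nabla z\|_2^2\dt\le\frac12\int\vr_0|v_0|^2\dx .
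\]

We show that $z=v$ by duality. Given $f\in C_c^\infty$, apply the same scheme to
\[
\vr(\partial_t\varphi+v\cdot\nabla\varphi)+\mu\Delta\varphi+\nabla\pi=f,\qquad\Div\varphi=0,\qquad\varphi(T)=0 .
\]
Multiply by $\partial_t\varphi$ and use
\begin{gather*}
\|\Delta\varphi\|_2\le c\big(\|\partial_t\varphi\|_2+\|v\cdot\nabla\varphi\|_2+\|f\|_2\big),\\
\|v\cdot\nabla\varphi\|_2^2\le c\|v\|_4^2\|\nabla\varphi\|_2\|\Delta\varphi\|_2 .
\end{gather*}
Since $v\in L^4L^4$, Gronwall's lemma yields a solution $\varphi\in W^{1,2}(0,T;L^2)\cap L^2W^{2,2}$. By density it is an admissible test function in the equation for $z-v$, and it gives $\iint(z-v)\cdot f=0$. This completes the proof of Theorem \ref{T2}.

\section{Smooth potential temperature}\label{S}

In this section $F=0$, so $\tilde Z_\ep=1$.

\subsection{The whole space}

We prove Theorem \ref{T3}. Here $\vr(t)$ is not known in advance to be smooth. Instead of excluding its modes, we show that the sound leaves during the initial layer and does not return. The goal is the inequality
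\begin{equation}\label{red}
\int\vr\Big(\frac12|v|^2+\K\Big)(\tau)\dx+\mu\int_0^\tau\|\nabla v\|_2^2\dt\le\frac12\int\vr_0|v_0|^2\dx\quad\text{for a.a. }\tau,
\end{equation}
whose right-hand side contains no acoustic energy. Let $\Theta_0=1$ for $|x|\ge R$, and write $D(u,b)=\int\bS(\nabla u):\nabla b\dx$.

\emph{Step 1: outgoing waves.} Let $U_0=(s_0,u_0)$. Its orthogonal projection onto $\ker A_0$ is $(0,v_0)$. We use classical scattering theory for the smooth medium $\vr_0$. The operator $A_0$ has no non-zero eigenvalue, by Rellich's uniqueness theorem and unique continuation. It has no singular continuous spectrum, and its wave operators relative to $L$ exist and are complete \cite{SW1,SW2}. Hence there is $Y^+\in(\ker L)^\perp$ such that
\begin{equation}\label{scat}
\|e^{-\ell A_0}U_0-(0,v_0)-e^{-\ell L}Y^+\|_2\to0\quad\text{as }\ell\to\infty,
\end{equation}
and
\begin{equation}\label{e0}
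\lim_{\ep\to0}\E_\ep(0)=\frac12\ip{U_0}{U_0}_0=\frac12\int\vr_0|v_0|^2\dx+\frac12\|Y^+\|_2^2 .
\end{equation}

Choose $Y^0=(\sigma^0,\nabla\psi^0)$ close to $Y^+$ in $L^2$, where $\sigma^0$ and $\psi^0$ have Fourier transforms in $C_c^\infty(\R^3\setminus\{0\})$. Let $Y_\ep=(\sigma_\ep,b_\ep)$ solve
\[
\partial_tY_\ep+\ep^{-1}LY_\ep=(0,\Div\bS(\nabla b_\ep)),\qquad Y_\ep(0)=Y^0 .
\]
Then
\begin{equation}\label{eY}
\frac12\|Y_\ep(\tau)\|_2^2+\int_0^\tau D(b_\ep,b_\ep)\dt=\frac12\|Y^0\|_2^2 .
\end{equation}
The field $b_\ep$ remains a gradient. With $2\nu=\frac43\mu+\lambda$, the eigenvalues of the symbol are $-\nu|\xi|^2\pm{\rm i}\ep^{-1}|\xi|(1-\ep^2\nu^2|\xi|^2)^{1/2}$. So the Fourier transform of $Y_\ep$ is $\sum_\pm e^{\pm{\rm i}t|\xi|/\ep}a_\ep^\pm(t,\xi)$, where the amplitudes are supported in a fixed annulus and bounded with all $\xi$-derivatives. Stationary and non-stationary phase give
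\begin{equation}\label{disp}
\|Y_\ep(t)\|_{W^{2,\infty}}\le\frac c{1+t/\ep},\qquad\sup_{|x|\le R+t/(2\ep)}|\nabla\sigma_\ep(t,x)|\le\frac c{(1+t/\ep)^2}.
\end{equation}

\emph{Step 2: correlation with the solution.} Put $I_\ep=\ip{V_\ep}{Y_\ep}$. Testing \eqref{ac} with the Schwartz function $Y_\ep$, we find
\begin{align*}
I_\ep'+2D(\ue,b_\ep)={}&\frac1\ep\int\vre(\The-1)\ue\cdot\nabla\sigma_\ep\dx+\int(\vre-1)\ue\cdot\Div\bS(\nabla b_\ep)\dx\\
&+\int\Big[\vre\ue\otimes\ue:\nabla b_\ep+\frac{\gamma-1}{\ep^2}H(Z_\ep|1)\Div b_\ep\Big]\dx .
\end{align*}
Writing $\vre-1=\vre(1-\The)+(Z_\ep-1)$, we get $\|(\vre-1)\ue\|_1\le c(1+\|\ue\|_2)$ from Section \ref{B}. By \eqref{disp}, the last two integrals tend to zero in $L^1(0,T)$.

The first integral is singular. It is controlled because the medium cannot keep up with the sound. Indeed, \eqref{mom} with $\phi\uparrow(|x|-R)_+$ gives $\int(|x|-R)_+^2m_\ep(t)\dx\le ct^2$, whence
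\[
\int_{|x|>R+t/(2\ep)}m_\ep(t)\dx\le c\ep^2 .
\]
Split the integral at $|x|=R+t/(2\ep)$, and use \eqref{disp} and the Cauchy--Schwarz inequality. The singular term is at most
\[
\frac{c}{\ep(1+t/\ep)^2}+\frac c{1+t/\ep}.
\]
For fixed $\ell\ge1$ we also have $\int_0^{\ep\ell}|D(\ue,b_\ep)|\dt\to0$. Thus, uniformly for $\ep\ell\le\tau\le T$,
\begin{equation}\label{corr}
\Big|I_\ep(\tau)+2\int_0^\tau D(\ue,b_\ep)\dt-I_\ep(\ep\ell)\Big|\le\frac c\ell+o(1).
\end{equation}

\emph{Step 3: the initial layer.} Use the fast time $\ell=t/\ep$. By \eqref{ren}, $Z_\ep G(\The)\to G(\Theta_0)$ in distributions for every $G$. As in Section \ref{flow}, $\The\to\Theta_0$ strongly on bounded sets of $(\ell,x)$. By \eqref{ac} and \eqref{b1}, $V_\ep$ is equicontinuous in $\ell$ with values in tempered distributions. Its limit has the form $B_0\tilde U$, where $\tilde U\in L^\infty\mathcal H$ solves $B_0\partial_\ell\tilde U+L\tilde U=0$ with datum $U_0$. Hence $\tilde U=e^{-\ell A_0}U_0$, and
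\[
\lim_{\ep\to0}I_\ep(\ep\ell)=\ip{B_0e^{-\ell A_0}U_0}{e^{-\ell L}Y^0}.
\]
As $\ell\to\infty$, $e^{-\ell L}Y^0\to0$ uniformly and weakly in $L^2$. By \eqref{scat}, the right-hand side tends to $\ip{Y^+}{Y^0}$. So \eqref{corr} gives
\begin{equation}\label{corr2}
I_\ep(\tau)+2\int_0^\tau D(\ue,b_\ep)\dt\to\ip{Y^+}{Y^0}\quad\text{locally uniformly on }(0,T].
\end{equation}

\emph{Step 4: proof of \eqref{red}.} Add \eqref{en} and \eqref{eY}, subtract \eqref{corr2}, and use \eqref{e0}. Since $H''(1)=1$, convex duality gives
\[
\ep^{-2}H(Z_\ep|1)-s_\ep\sigma_\ep+\tfrac12\sigma_\ep^2\ge-c\ep|\sigma_\ep|^3 .
\]
Moreover $\int(\vre-1)|b_\ep|^2\dx\to0$ locally uniformly on $(0,T]$, because $\vre-1$ is bounded in $L^1+L^2$. We arrive at
\begin{multline*}
\frac12\int\vre|\ue-b_\ep|^2(\tau)\dx+\int_0^\tau D(\ue-b_\ep,\ue-b_\ep)\dt\\
\le\frac12\int\vr_0|v_0|^2\dx+\frac12\|Y^+-Y^0\|_2^2+o(1).
\end{multline*}
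Restrict the first integral to a ball, and integrate against a non-negative function in $C_c(0,T)$. Let $\ep\to0$, using \eqref{b5}, \eqref{rey}, \eqref{disp} and weak lower semicontinuity. Then enlarge the ball and let $Y^0\to Y^+$. This proves \eqref{red}.

\emph{Step 5: relative energy.} Put $z=v-\hat v$. Test the limit momentum equation, in the form containing $\cR$, with $\hat v$. Test the continuity equation with $\frac12|\hat v|^2$. Together with \eqref{red} and the equation for $\hat v$, this gives
\begin{multline*}
\int\vr\Big(\frac12|z|^2+\K\Big)(\tau)\dx+\mu\int_0^\tau\|\nabla z\|_2^2\dt\\
\le-\int_0^\tau\!\!\int\big[\vr(z\otimes z+\cR):\nabla\hat v+(\vr-\hat\vr)(\partial_t\hat v+\hat v\cdot\nabla\hat v)\cdot z\big]\dx\dt .
\end{multline*}
The renormalized transport equation for $\vr-\hat\vr$ gives
\[
\frac12\|(\vr-\hat\vr)(\tau)\|_2^2=-\int_0^\tau\!\!\int(\vr-\hat\vr)\,z\cdot\nabla\hat\vr\dx\dt .
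\]
We have $|\cR|\le2\K$, and $\hat v$, $\nabla\hat v$, $\partial_t\hat v$, $\nabla\hat\vr$ are bounded. Gronwall's lemma yields $z=0$, $\K=0$ and $\vr=\hat\vr$, which is Theorem \ref{T3}.

\subsection{The torus}

We prove Theorem \ref{T4}.

\emph{Step 1: the data.} Let $\Theta_0=1+\delta\theta$, where $\theta=\sum_{j=1}^3j\cos2x_j$. The eigenvalue $1$ of $-\Delta$ has the eigenfunctions $\cos x_j$ and $\sin x_j$. On their span, the form $\int\theta|\nabla\phi|^2$ is diagonal, with the six distinct eigenvalues $\mp j/2$. By analytic perturbation theory and elliptic regularity, for small $\delta>0$ the operator $-\Div(\Theta_0\nabla)$ has a simple eigenvalue $\omega^2>0$ with eigenfunction $q=\cos x_1+O(\delta)$ in $C^2$. For $w=\Theta_0\nabla q$,
\[
\nabla\Theta_0\times\nabla|w|^2=\delta\,\nabla\theta\times\nabla\sin^2x_1+O(\delta^2)\not\equiv0 .
\]
So $\vr_0\nabla|w|^2$ is not a gradient, and there is a smooth solenoidal $\varphi$ with
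\begin{equation}\label{nz}
\int\vr_0\nabla|w|^2\cdot\varphi\dx\ne0 .
\end{equation}
Fix $\delta$, rescale $q$ so that $\int\vr_0|w|^2=\omega^2\int q^2=1$, and take $u_0=w$.

\emph{Step 2: the mode persists.} Let $\Theta_{0,\ep}=\Theta_0$. By Alazard's theorem \cite[Theorems 1.2 and 2.7]{Al}, applied without heat conduction and viscous heating, classical solutions exist on an interval $[0,T_0]$ independent of $\ep$, and $(s_\ep,\ue,\The)$ is bounded in $C([0,T_0];W^{6,2})$. Hence $\partial_t\The=-\ue\cdot\nabla\The$ is bounded in $C^2$.

Put $\mathcal A_\ep(s,u)=(\Div u,\The\nabla s)$. Then $U_\ep=(s_\ep,\ue)$ satisfies
\begin{equation}\label{cl}
\partial_tU_\ep+\ep^{-1}\mathcal A_\ep U_\ep=O(1)\quad\text{in }W^{2,2}.
\end{equation}
The function $(\mathcal A_\ep^2+\omega^2)U_\ep$ satisfies the same equation with a right-hand side bounded in $L^2$, and it vanishes at $t=0$. The operator $\mathcal A_\ep$ is skew-adjoint for the weight $\operatorname{diag}(1,1/\The)$, whose time derivative is bounded. Since $\The=\Theta_0+O(t)$ in $C^2$, the energy estimates for these two equations give
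\[
\ip{U_\ep}{U_\ep}_0=1+O(t),\qquad\|(A_0^2+\omega^2)U_\ep\|_2=O(t),
\]
uniformly in $\ep$. The point $-\omega^2$ is isolated in the spectrum of $A_0^2$, and its eigenspace has the orthonormal basis $(\omega q,0)$, $(0,w)$. With $\alpha_\ep=\omega\int s_\ep q$ and $\beta_\ep=\int\ue\cdot\nabla q$, we conclude that
\[
\|\ue-\beta_\ep w\|_2=O(t),\qquad\alpha_\ep^2+\beta_\ep^2=1+O(t).
\]

By \eqref{cl}, $\ep\alpha_\ep'=\omega\beta_\ep+O(\ep)$ and $\ep\beta_\ep'=-\omega\alpha_\ep+O(t+\ep)$. So $\beta_\ep\to0$ weakly, and
\[
\ep(\alpha_\ep\beta_\ep)'=\omega(\beta_\ep^2-\alpha_\ep^2)+O(t+\ep).
\]
Every weak limit of $\beta_\ep^2$ therefore equals $\frac12+O(t)$. It follows that $v=O(t)$ in $L^2$ and $\cR=\frac12w\otimes w+O(t)$ in $L^1$. By \eqref{force},
\[
\int\vr\nabla\K\cdot\varphi\dx=\int\vr\cR:\nabla\varphi\dx=\frac14\int\vr_0\nabla|w|^2\cdot\varphi\dx+O(t).
\]
By \eqref{nz}, this is non-zero for a.a.\ small $t$. The limit satisfies \eqref{wt} with this $\K$, so it cannot satisfy \eqref{wt} with $\K=0$. This proves (i).

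\emph{Step 3: a vanishing perturbation removes the force.} By Proposition \ref{Pgen}, there are $\theta^n\to0$ in $C^{0,\alpha}$ such that $\Theta_0+\theta^n$ is rough. Let $\theta^n_\ep$ be the mollification of $\theta^n$ at scale $\ep$. Fix a large $n$ and take $\Theta_{0,\ep}=\Theta_0+\theta_\ep^n$. Theorem \ref{T2}(c) applies to every sequence of weak solutions with these data. Hence
\[
\|\Div\ue\|_{L^2W^{-1,2}}\to0\quad\text{as }\ep\to0,
\]
uniformly over all such solutions. This remains true if $n=n(\ep)\to\infty$ slowly enough, and then $\Theta_{0,\ep}\to\Theta_0$ in $C^{0,\alpha}$.

For this diagonal family, apply \eqref{cov} and \eqref{rep} with $\Phi=\Psi=(0,\nabla\phi)$. We get $\Div w_j=0$ for all $j$ and a.a.\ $t$. By \eqref{mode}, $w_j=0$. Thus $\K=0$, which proves (ii).

\section{Concluding remarks}\label{C}

In the plane, Theorem \ref{T2} covers all data satisfying \eqref{data}. In $\R^3$ we have not proved that $\K=0$ for all such data. In particular, smooth data are not covered beyond a possible singularity of the incompressible flow. By Theorem \ref{T1}, the only obstruction is a medium $\vr(t)$ that has trapped modes for a set of times of positive measure. Divergence form operators with H\"older continuous matrix coefficients can have compactly supported eigenfunctions \cite{Fi}. For scalar coefficients, unique continuation has recently been proved in the class $C^{0,1/2}$ \cite{UC}, but three-dimensional flows of finite energy are not known to preserve this regularity.

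In the infinite slab with complete slip, we obtain $\K=0$ only for rough data. The commutator argument of \cite{FKNZ} uses the horizontal translation invariance of the medium, which is lost when $\Theta$ varies at order one.

Finally, Theorem \ref{T1} describes $\K$ at almost every time but gives no evolution law for it. Such a law was derived formally in \cite{BDGL}. Theorem \ref{T4} shows that a proof of it must assume more than convergence of the initial potential temperature in $C^{0,\alpha}$, $\alpha<1$.

\end{document}
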